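# Central limit theorems for empirical optimal transport potentials, maps and matchings in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ have a positive Lipschitz density on a convex body in $\mathbb R^d$, and let $\nu$ be an arbitrary compactly supported probability measure. We prove that the unregularized empirical Brenier potential, map and plan from $\mu$ to $\nu$, centered at their means, have Gaussian fluctuations at rate $n^{-1/2}$ in every dimension $d\ge2$. We prove the same for the optimal matching between two independent samples. No regularity of $\nu$ or of the transport map is assumed, and the linearizations are uniform in $\nu$. For targets with a density, such limit theorems were known only for $d\le3$, with one sample and a smooth transport map. A main ingredient is that Brenier potentials and plans are Lipschitz functions of the target in total variation.

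## 1. Introduction

### 1.1 Setting

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be bounded, open and convex. Let $\mu=\rho\,dx$ be a probability measure on $\Omega$, with $\rho$ Lipschitz and strictly positive on $\overline\Omega$. Let $B=\{|y|\le R\}$, and let $\mathcal P$ be the set of **all** probability measures on $B$, with the weak topology.

For $\nu\in\mathcal P$, let $\varphi_\nu$ be the convex function with $\int\varphi_\nu\,d\mu=0$ whose gradient $T_\nu=\nabla\varphi_\nu$ pushes $\mu$ to $\nu$. We study the statistics
$$
\theta(\nu)=\int h\,\varphi_\nu\,d\mu+\int F(x,T_\nu(x))\,d\mu(x),
$$
where $h$ is bounded, $\int h\,d\mu=0$, and $F\in C^2(\overline\Omega\times B)$. They test the potential (take $F=0$), the map (take $F=V(x)\cdot y$) and the plan.

Let $X_i\sim\mu$ and $Y_i\sim\nu$ be independent, and put $\hat\nu_n=\frac1n\sum_{i\le n}\delta_{Y_i}$. Let $\pi$ be a permutation minimizing $\sum_{k\le n}|X_k-Y_{\pi(k)}|^2$. The points $Y_{\pi(k)}$ are almost surely uniquely determined. Put
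$$
\Theta_n=\frac1n\sum_{k=1}^nF(X_k,Y_{\pi(k)}).
$$

### 1.2 Previous results

For the optimal *cost*, del Barrio and Loubes [dBL] proved a central limit theorem (CLT), centered at the mean, in every dimension. The degenerate case where $\mu=\nu$ is uniform on the torus was recently settled by Feng and Mordant [FM] and Feng [F].

Much less was known about the *optimizers*.

- González-Sanz, Mordant and Sheng [GMS] prove a functional CLT and bootstrap consistency for $\varphi_{\hat\nu_n}$ when $d\le3$ and $\varphi_\nu$ is $C^{3,\alpha}$ and strongly convex. For $d\ge4$ they show that the $L^1$ error is $n^{-2/d}$ up to logarithms, and obtain no limit law.
- Functionals of the empirical map are treated in [GSWA] and by Kono [K], again for smooth transport and $d\le3$.
- Goldman and Huesmann [GH] obtain Gaussian limits for averaged displacements, for the uniform measure on the torus and $d=2,3$.
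- Limit theorems in general dimension require a fixed finite target [dBGL, SGK], entropic regularization [GLN], or smoothing of the sample [MBNW2].

The arguments of [GMS, GSWA, K] linearize around the smooth population map. The remainder is at best of order $n^{-2/d}$, which causes the restriction $d\le3$. I know of no earlier CLT for general test functions of the two-sample matching between continuous laws in any dimension $d\ge2$.

### 1.3 New results

**Theorem A (one sample).** *For every $\nu\in\mathcal P$ there is a bounded function $u_\nu$, with $\int u_\nu\,d\nu=0$, such that*
$$
\lim_{n\to\infty}\ \sup_{\nu\in\mathcal P}\ n\operatorname{Var}\Big(\theta(\hat\nu_n)-\frac1n\sum_{i=1}^nu_\nu(Y_i)\Big)=0 .
$$
*In particular,*
$$\sqrt n\,\big(\theta(\hat\nu_n)-\mathbb E\theta(\hat\nu_n)\big)\Rightarrow N\big(0,\operatorname{Var}_\nu u_\nu\big).$$
*The map $\nu\mapsto g_\nu:=u_\nu\circ T_\nu$ is continuous from $\mathcal P$ to $L^2(\mu)$.*

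The function $u_\nu$ is the influence function of $\theta$. For continuous $k$ with $\int k\,d\nu=0$,
$$
\frac d{dt}\Big|_{t=0}\theta\big((1+tk)\nu\big)=\int u_\nu k\,d\nu. \tag{1.1}
$$
If $\varphi_\nu\in C^2(\overline\Omega)$ has positive definite Hessian, then $g_\nu$ is the mean-zero solution in $H^1(\Omega)$ of
$$
\int (D^2\varphi_\nu)^{-1}\nabla g_\nu\cdot\nabla v\,d\mu=\int\big(hv+\nabla_yF(x,T_\nu)\cdot\nabla v\big)\,d\mu\qquad\text{for all }v\in H^1(\Omega). \tag{1.2}
$$
So the covariance found in [GMS] for $d\le3$ is the correct one in every dimension.

**Theorem B (optimal matching).** *Let $h=0$ and $a_\nu(x)=F(x,T_\nu(x))-g_\nu(x)$. Then*
$$
\lim_{n\to\infty}\ \sup_{\nu\in\mathcal P}\ n\operatorname{Var}\Big(\Theta_n-\frac1n\sum_{i=1}^na_\nu(X_i)-\frac1n\sum_{i=1}^nu_\nu(Y_i)\Big)=0 .
$$
*In particular, $\sqrt n(\Theta_n-\mathbb E\Theta_n)\Rightarrow N(0,\operatorname{Var}_\mu a_\nu+\operatorname{Var}_\nu u_\nu)$.*

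**Theorem C (stability in total variation).** *For $p>d$ there is $C=C(\Omega,\rho,R,p)$ such that, for all $\nu,\nu'\in\mathcal P$,*
$$
|\theta(\nu)-\theta(\nu')|\le C\big(\|h\|_{L^p(\mu)}+\|F\|_{C^2}\big)\|\nu-\nu'\|_{TV}.
$$
*Consequently $\|\varphi_\nu-\varphi_{\nu'}\|_{L^q(\mu)}\le C_q\|\nu-\nu'\|_{TV}$ for $1\le q<d/(d-1)$. Moreover,*
$$\mathbb P\big(|\theta(\hat\nu_n)-\mathbb E\theta(\hat\nu_n)|>t\big)\le2e^{-cnt^2},$$
*with $c>0$ independent of $n$, $t$ and $\nu$.*

The $L^q$ bound fails for $q>d/(d-1)$. On the unit cube, the potentials $0$ and $(t-\sum_ix_i)_+$ are at $L^q$ distance of order $t^{1+d/q}$ modulo constants, while their targets are at distance of order $t^d$. Wasserstein stability estimates, such as those of [DeM, LM, R], do not give Theorem C: even a Lipschitz bound in $W_2$ yields only $\|\nu-\nu'\|_{TV}^{1/2}$.

Section 7 deduces functional CLTs and consistency of the bootstrap.

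**Scope.** Centering at the mean cannot be avoided when $d\ge4$. Take $\nu=\mu$, $h=0$ and $F=|x-y|^2$. Then $u_\nu=0$ by (1.2), but $\theta(\hat\nu_n)-\theta(\nu)=W_2^2(\mu,\hat\nu_n)\ge cn^{-2/d}$. Our theorems say that, for these statistics, the curse of dimensionality lies entirely in the deterministic bias. We do not compute that bias. For smooth transport and $d\le3$ it is negligible, also for the matching (Section 7). In that regime [GMS] allow nonconvex smooth domains and obtain a stronger topology than ours.

### 1.4 Method

We linearize at the discrete target instead of the population map. The linearized operator is the graph Laplacian of the Laguerre cells, which Feng [F] also uses, for the cost on the torus. We use no information on the shapes of the cells.

1. The Laplacian satisfies a Sobolev inequality that is uniform over all Laguerre diagrams. This gives Theorem C (Section 2).
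2. Its Dirichlet forms converge whenever the targets converge weakly. The Prékopa–Leindler inequality replaces regularity theory in the proof (Section 3).
3. The discrete influence functions converge even at atoms of vanishing mass (Section 4). The Efron–Stein linearization of [dBL] then gives Theorem A (Section 5).
4. Xu [X] showed that deleting one source point from a matching produces a Laguerre diagram with Dirichlet cell masses. We show that, given this diagram, the remaining source points form a determinantal process. This leads to Theorem B (Section 6).

## 2. Finitely supported targets

Translate so that $0\in\Omega$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$. Constants $C,c$ depend only on $\Omega,\rho,R$ and the exponents, and from Section 3 on also on $h,F$. They never depend on the target.

Let $\mathcal K$ be the compact space of convex $R$-Lipschitz functions on $\overline\Omega$, modulo constants, with uniform convergence. Convergence in $\mathcal K$ implies a.e. convergence of gradients. Hence, by Brenier's theorem, $\varphi\mapsto(\nabla\varphi)_\#\mu$ is a homeomorphism from $\mathcal K$ to $\mathcal P$, and $\theta$ is continuous. Finitely supported targets correspond to *polyhedral* potentials, that is, finite maxima of affine functions. These are dense in $\mathcal K$.

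### 2.1 Laguerre diagrams

Fix distinct $y_1,\dots,y_N\in B$. For $z\in\mathbb R^N$ put
$$
\varphi_z(x)=\max_i(x\cdot y_i+z_i),\qquad C_i(z)=\{x\in\Omega:\varphi_z(x)=x\cdot y_i+z_i\},\qquad m_i(z)=\mu(C_i(z)).
$$
Let $U=\{z:m_i(z)>0\text{ for all }i\}$. For $z\in U$ let $\Sigma_{ij}=C_i\cap C_j$ and
$$
\sigma=\sum_{i<j}\frac{\rho}{|y_i-y_j|}\,\mathcal H^{d-1}|_{\Sigma_{ij}}.
$$
Then $\sigma$-almost every point lies in exactly two cells.

We identify $v\in\mathbb R^N$ with the function $\sum_iv_i1_{C_i}$. On $\Sigma_{ij}$, $i<j$, write $\partial v=v_j-v_i$ and $\partial y=y_j-y_i$. Define
$$
(Lv)_i=\sum_{j\ne i}\sigma(\Sigma_{ij})(v_i-v_j),\qquad \mathcal E(v)=\langle v,Lv\rangle=\int(\partial v)^2d\sigma .
$$

We use two standard facts [GLSY, KMT].

- For Lipschitz $f$, the map $z\mapsto\int_{C_i(z)}f\,d\mu$ is $C^1$ on $U$. Its derivative in the direction $v$ is $\sum_{j\ne i}(v_i-v_j)\int_{\Sigma_{ij}}f\,d\sigma$. In particular $Dm=L$.
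- The map $m$ is a $C^1$ diffeomorphism from $U/\mathbb R\mathbf 1$ onto the open simplex.

Put
$$
q_i=\sum_{j\ne i}\sigma(\Sigma_{ij})|y_i-y_j|^2,\qquad b_i=\int_{\overline C_i\cap\partial\Omega}\rho\,d\mathcal H^{d-1}.
$$
The outer normal of $C_i$ on $\Sigma_{ij}$ is $(y_j-y_i)/|y_j-y_i|$. Thus, for a Lipschitz vector field $W$,
$$
\sum_{j\ne i}\int_{\Sigma_{ij}}W\cdot(y_j-y_i)\,d\sigma=\int_{C_i}\operatorname{div}(\rho W)\,dx-\int_{\overline C_i\cap\partial\Omega}\rho\,W\cdot\mathbf n\,d\mathcal H^{d-1}. \tag{2.1}
$$

**Lemma 2.1 (barrier).** *Normalize $z$ by $\int\varphi_z\,d\mu=0$. There is a constant $A$ such that $w_i=|y_i|^2+Az_i$ satisfies*
$$
|w|\le C,\qquad|\partial w|\le C|\partial y|,\qquad (Lw)_i\le Cm_i-q_i-b_i .
$$
*In particular, $\sum_i(q_i+b_i)\le C$.*

*Proof.* We have $z_i=\varphi_z(x)-x\cdot y_i$ on $C_i$, and $z_i-z_j=x\cdot(y_j-y_i)$ on $\Sigma_{ij}$. This gives the first two bounds.

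Since $|y_i|^2-|y_j|^2=-|y_j-y_i|^2-2y_i\cdot(y_j-y_i)$, identity (2.1) with $W=y_i$ gives
$$(L|y|^2)_i\le-q_i+C(m_i+b_i).$$
By convexity, $x\cdot\mathbf n\ge r_0>0$ on $\partial\Omega$. So (2.1) with $W=x$ gives $(Lz)_i\le Cm_i-r_0b_i$. Take $A$ large. The last assertion follows from $\sum_i(Lw)_i=0$. ∎

### 2.2 A uniform Sobolev inequality

**Lemma 2.2.** *Let $v\in\mathbb R^N$ have $\mu$-median zero or $\mu$-mean zero, and extend it by zero outside $\Omega$. Then*
$$
\|v\|^2_{2d/(d-1)}\le C\mathcal E(v),\qquad\int_{\mathbb R^d}|v(x+a)-v(x)|^2dx\le C|a|\,\mathcal E(v)\quad(a\in\mathbb R^d). \tag{2.2}
$$
*Consequently:*

(i) *The mean-zero functions with $\mathcal E(v)\le1$, taken over all diagrams, form a precompact subset of $L^2(\mu)$.*

(ii) *The nonzero eigenvalues $\lambda_1\le\dots\le\lambda_{N-1}$ of $\mathcal E$ relative to $\|\cdot\|_2^2$ satisfy $\lambda_l\ge c\,l^{1/d}$.*

*Proof.* Suppose that the median is zero. Let $f=v|v|$ and $J=\int|\partial f||\partial y|\,d\sigma$. Then $J$ is comparable to the total variation of $f$ in $\Omega$. Since $f$ has median zero, the Poincaré inequality in $BV$ gives $\|v\|_2^2=\|f\|_1\le CJ$.

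Multiply the last inequality of Lemma 2.1 by $v_i^2$ and sum. Since $|\partial(v^2)|\le|\partial f|$,
$$
\sum_iq_iv_i^2\le C\|v\|_2^2-\int\partial(v^2)\,\partial w\,d\sigma\le CJ .
$$
On $\Sigma_{ij}$ we have $|\partial f|\le(|v_i|+|v_j|)|\partial v|$. By Cauchy–Schwarz,
$$
J^2\le2\,\mathcal E(v)\sum_iq_iv_i^2\le C\mathcal E(v)J .
$$
Hence $J\le C\mathcal E(v)$. By the trace inequality, $\|f\|_{BV(\mathbb R^d)}\le C\mathcal E(v)$.

The embedding $BV\subset L^{d/(d-1)}$ gives the first bound in (2.2). The second follows from the translation estimate in $BV$ and the inequality $(s-t)^2\le2\,\big|s|s|-t|t|\big|$.

If $v$ has mean zero and median $v_0$, then $|v_0|\le\|v-v_0\|_1\le C\mathcal E(v)^{1/2}$. Writing $v=(v-v_0)1_\Omega+v_01_\Omega$ gives (2.2) in this case too.

Statement (i) is the Riesz–Kolmogorov theorem. For (ii), tile $\mathbb R^d$ by cubes $Q$ of side $r\le1$. Suppose that $\int v\,d\mu=0$ and $\int_Qv\,dx=0$ for all $Q$. These are at most $Cr^{-d}$ linear conditions, and they imply
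$$
\int v^2dx=\sum_Q\frac1{2r^d}\iint_{Q\times Q}|v(x)-v(x')|^2dx\,dx'\le Cr\,\mathcal E(v).
$$
By the min–max principle, $\lambda_l\ge c/r$ for $l\ge Cr^{-d}$. Also $\lambda_1\ge c$ by (2.2). ∎

**Lemma 2.3 (maximum principle).** *Let $p>d$. If $(Lv)_i\le\int_{C_i}f\,d\mu$ for all $i$, then $\max v\le\operatorname{med}v+C\|f\|_p$.*

*Proof.* We use Stampacchia's iteration. Assume that the median is zero. Put $\kappa=2d/(d-1)$, and for $k\ge0$ put $v^{[k]}=(v-k)_+$ and $a(k)=\mu(v>k)$. By (2.2) and Hölder's inequality,
$$
c\|v^{[k]}\|_\kappa^2\le\mathcal E(v^{[k]})\le\langle v^{[k]},Lv\rangle\le\|f\|_p\,\|v^{[k]}\|_\kappa\,a(k)^{1-1/p-1/\kappa}.
$$
Hence, for $l>k$,
$$a(l)\le\Big(\frac{C\|f\|_p}{l-k}\Big)^\kappa a(k)^\beta,\qquad\beta=\kappa(1-1/p)-1.$$
The condition $p>d$ says exactly that $\beta>1$. Iterating along $k_j=C'\|f\|_p(1-2^{-j})$, with $C'$ large, gives $a(k_j)\to0$. ∎

### 2.3 The discrete influence function and Theorem C

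Let $\nu=\sum_im_i(z)\delta_{y_i}$ with $z\in U$. For $x\in\Sigma_{ij}$, $i<j$, put
$$\omega(x)=F(x,y_j)-F(x,y_i).$$
By Lemma 2.1, $\|\omega\|_{L^2(\sigma)}\le C\|F\|_{C^2}$. The derivative of $\theta$ with respect to $z$ in the direction $v$ is
$$
\langle s,v\rangle=\int hv\,d\mu+\int\omega\,\partial v\,d\sigma, \tag{2.3}
$$
where
$$
s_i=\int_{C_i}h\,d\mu+\sum_{j\ne i}\int_{\Sigma_{ij}}\big(F(x,y_i)-F(x,y_j)\big)d\sigma .
$$
Define $u\in\mathbb R^N$ by $Lu=s$ and $\sum_im_iu_i=0$, and set $u_\nu(y_i)=u_i$. As a function on $\Omega$, $u$ is $g_\nu=u_\nu\circ T_\nu$.

Since $Dm=L$, we have $d\theta=\langle u,dm\rangle$. So for finitely supported $\nu_0,\nu_1$ and $\nu_t=(1-t)\nu_0+t\nu_1$,
$$
\theta(\nu_1)-\theta(\nu_0)=\int_0^1\!\!\int u_{\nu_t}\,d(\nu_1-\nu_0)\,dt . \tag{2.4}
$$
Here all atoms of $\nu_0+\nu_1$ have positive mass for $0<t<1$. The endpoints are handled by continuity of $\theta$ and the bound on $u$ that we now prove.

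Expand $F(x,y_j)$ to first order at $y_i$, and apply (2.1) with $W=\nabla_yF(\cdot,y_i)$. This gives
$$
|s_i|\le\int_{C_i}|h|\,d\mu+K(m_i+b_i+q_i),\qquad K:=C\|F\|_{C^2}.
$$
By Lemma 2.1, for both signs,
$$
\big(L(\pm u+Kw)\big)_i\le\int_{C_i}(|h|+CK)\,d\mu. \tag{2.5}
$$
Lemma 2.3 and $|w|\le C$ now bound the oscillation of $u$. Therefore
$$
\|u\|_\infty\le C\big(\|h\|_p+\|F\|_{C^2}\big),\qquad\mathcal E(u)=\langle s,u\rangle\le C\big(\|h\|_p+\|F\|_{C^2}\big)^2. \tag{2.6}
$$

*Proof of Theorem C.* For finitely supported measures, combine (2.4) and (2.6). In general, push $\nu$ and $\nu'$ forward by a common Borel map $B\to B$ with finite range that moves points by at most $\varepsilon$. This does not increase their total variation distance. Let $\varepsilon\to0$ and use the continuity of $\theta$. The $L^q$ bound follows by duality, and the tail bound from McDiarmid's inequality. ∎

### 2.4 Finite perturbations

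For $z\in U$, $v\in\mathbb R^N$ and $t>0$, put
$$
v^t(x)=\frac{\varphi_{z+tv}(x)-\varphi_z(x)}t=\max_i\Big\{v_i-\frac{\varphi_z(x)-x\cdot y_i-z_i}t\Big\}. \tag{2.7}
$$
This function is at least $v_i$ on $C_i(z)$, and at most $v_i$ on $C_i(z+tv)$. Hence $v^t\ge v$ a.e., and
$$
\int(v^t-v)\,d\mu\le\langle v,\,m(z+tv)-m(z)\rangle. \tag{2.8}
$$

**Lemma 2.4.** *There is a constant $C_\rho$, equal to $1$ if $\rho$ is constant, such that*
$$
m_i(z+tv)\le C_\rho\,m_i(z)\exp\big(t(Lv)_i/m_i(z)\big).
$$

*Proof.* We may assume $m_i(z+tv)>0$. Let $\gamma=\operatorname{diam}(\Omega)\operatorname{Lip}(\log\rho)$. For $0<r<1$,
$$
C_i(z+rtv)\supset(1-r)C_i(z)+rC_i(z+tv),\qquad\rho\big((1-r)x+rx'\big)\ge e^{-2r\gamma}\rho(x)^{1-r}\rho(x')^r .
$$
The Prékopa–Leindler inequality gives
$$m_i(z+rtv)\ge e^{-2r\gamma}m_i(z)^{1-r}m_i(z+tv)^r.$$
Take logarithms and differentiate at $r=0$. The claim follows with $C_\rho=e^{2\gamma}$. ∎

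## 3. Convergence of the Dirichlet forms

For $\varphi\in\mathcal K$, the Hessian is a finite matrix-valued measure on $\Omega$. Write $D^2\varphi=H\tau$, where $\tau=\Delta\varphi$ and $H\ge0$. For $V\in C_c^1(\Omega;\mathbb R^d)$ and $g\in L^2(\Omega)$, define
$$
Q_\varphi(V)=\int\rho^{-1}\,V\cdot HV\,d\tau,\qquad\mathcal E_\varphi(g)=\sup_V\Big\{-2\int g\operatorname{div}V\,dx-Q_\varphi(V)\Big\}.
$$
As a supremum of continuous linear functions of the pair $(\varphi,g)$, this energy is jointly convex and lower semicontinuous.

By the Riesz representation theorem, $\mathcal E_\varphi(g)<\infty$ if and only if $Dg=H\xi\,\tau$ for a vector field $\xi$ with $\int\xi\cdot H\xi\,d\tau<\infty$. In that case
$$
\mathcal E_\varphi(g)=\int\rho\;\xi\cdot H\xi\,d\tau. \tag{3.1}
$$
So $\mathcal E_\varphi$ is a quadratic form that vanishes only on constants. It depends linearly on $\rho$, and its domain does not depend on $\rho$. Two cases are explicit.

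- If $\varphi\in C^2(\overline\Omega)$ and $D^2\varphi>0$, then $\mathcal E_\varphi(g)=\int(D^2\varphi)^{-1}\nabla g\cdot\nabla g\,d\mu$, with domain $H^1(\Omega)$.
- If $\varphi$ is polyhedral, then $\rho D^2\varphi=(\partial y\otimes\partial y)\,\sigma$. The domain consists of the functions constant on cells, and $\mathcal E_\varphi$ is the form $\mathcal E$ of Section 2.

**Theorem 3.1.** *Let $\varphi\in\mathcal K$ and $\mathcal E_\varphi(g)<\infty$.*

(a) *For every sequence of polyhedral $\varphi_n\to\varphi$ in $\mathcal K$, there are $g_n\to g$ in $L^2$ with $\mathcal E_{\varphi_n}(g_n)\to\mathcal E_\varphi(g)$.*

(b) *There is a Borel function $f$ with $g=f\circ\nabla\varphi$ a.e.*

*Proof.* In Steps 1–4, $\rho$ is constant.

**Step 1: (a) holds for some polyhedral sequence.** By lower semicontinuity we only need $\limsup\mathcal E_{\varphi_n}(g_n)\le\mathcal E_\varphi(g)$.

For $\lambda<1$, the pair $(\varphi(\lambda\,\cdot),g(\lambda\,\cdot))$ has energy $\lambda^{-d}\mathcal E_\varphi(g)$ on the neighborhood $\Omega/\lambda$ of $\overline\Omega$. Its small translates have at most this energy on $\Omega$. By joint convexity, so do its mollifications. Adding $\varepsilon|x|^2$ to the potential does not increase the energy. By a diagonal argument we may therefore assume that $\varphi$ and $g$ are smooth on a convex neighborhood $\Omega'$ of $\overline\Omega$, with $D^2\varphi>0$ and $|\nabla\varphi|<R$. Then $g=f\circ\nabla\varphi$ on $\overline\Omega$ for some $f\in C_c^\infty(\mathbb R^d)$.

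Let $\varphi_n$ be finite maxima of tangent planes of $\varphi$ that converge to $\varphi$ locally uniformly in $\Omega'$. Their subgradients converge to $\nabla\varphi$ uniformly on $\overline\Omega$. Put $g_n=f\circ\nabla\varphi_n$ and $\xi=\nabla f\circ\nabla\varphi$. Then $g_n\to g$, and $\partial g_n=\xi\cdot\partial y+o(|\partial y|)$ uniformly on the facets. Since $\int|\partial y|^2d\sigma\le C$,
$$
\mathcal E_{\varphi_n}(g_n)=\rho\int_\Omega\xi\otimes\xi:D^2\varphi_n+o(1)\ \longrightarrow\ \rho\int_\Omega\xi\otimes\xi:D^2\varphi=\mathcal E_\varphi(g).
$$
The limit holds because $D^2\varphi_n\to D^2\varphi$ vaguely in $\Omega'$, these measures are positive semidefinite, and $D^2\varphi$ does not charge $\partial\Omega$.

**Step 2: a uniform expansion.** Fix $k$ with $|k|\le1$ and $\int k\,d\mu=0$. For $\varphi\in\mathcal K$ and $0<t\le1$, let $P_t\varphi$ be the Brenier potential from $\mu$ to $(\nabla\varphi)_\#((1+tk)\mu)$. Put
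$$
\mathcal D(\varphi)=\sup_g\Big\{2\int kg\,d\mu-\mathcal E_\varphi(g)\Big\},\qquad\mathcal D_t(\varphi)=\frac1t\int k\,(P_t\varphi-\varphi)\,d\mu .
$$
Each $\mathcal D_t$ is continuous on $\mathcal K$. We claim that
$$
|\mathcal D_t(\varphi)-\mathcal D(\varphi)|\le Ct\qquad\text{for all polyhedral }\varphi\in\mathcal K. \tag{3.2}
$$

Write $\varphi=\varphi_z$ with $z\in U$, and put $k_i=\int_{C_i}k\,d\mu$. Let $v$ be the mean-zero solution of $(Lv)_i=k_i$. Then $\mathcal D(\varphi)=\int kv\,d\mu$, and $|v|\le C$ by (2.6). Lemma 2.4, with $C_\rho=1$, gives
$$
m_i(z+tv)\le m_ie^{tk_i/m_i}\le m_i+tk_i+t^2m_i .
$$
The vectors $m(z+tv)$ and $(m_i+tk_i)_i$ both sum to one. The one-sided bound therefore implies that their $\ell^1$ distance is at most $2t^2$. They are the target masses of $\varphi_{z+tv}$ and $P_t\varphi$, respectively. By Theorem C,
$$\Big|\mathcal D_t(\varphi)-\int kv^t\,d\mu\Big|\le Ct.$$
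By (2.8), $\|v^t-v\|_1\le Ct$. This proves (3.2).

**Step 3: $\mathcal D$ is continuous.** By (3.2) and density, $\mathcal D_t$ converges uniformly on $\mathcal K$ as $t\to0$. The limit $\overline{\mathcal D}$ is continuous and equals $\mathcal D$ on polyhedral functions. Step 1 gives $\overline{\mathcal D}\ge\mathcal D$.

Conversely, let $\varphi_n\to\varphi$ be polyhedral. The mean-zero maximizers in $\mathcal D(\varphi_n)$ have bounded energy, so a subsequence converges in $L^2$ by Lemma 2.2(i). Lower semicontinuity gives $\overline{\mathcal D}(\varphi)\le\mathcal D(\varphi)$. Hence $\mathcal D=\lim_{t\to0}\mathcal D_t$ on all of $\mathcal K$, and $\mathcal D$ is continuous.

**Step 4: conclusion for constant $\rho$.** Work in the space $L_0^2$ of mean-zero functions. Every subsequence of $\mathcal E_{\varphi_n}$ has a further subsequence that Γ-converges to a convex lower semicontinuous functional $\mathcal F$ [DM, Theorem 8.5]. Lemma 2.2 gives equicoercivity, so the minimum values of linear perturbations converge.

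By Step 3 and homogeneity, the Legendre transforms of $\mathcal F$ and $\mathcal E_\varphi$ agree at every bounded $k$. By (2.2) they are at most $C\|k\|_2^2$ there, and by lower semicontinuity this bound holds on all of $L^2_0$. Being convex and locally bounded, they are continuous, so they agree everywhere. Thus $\mathcal F=\mathcal E_\varphi$. The whole sequence therefore Γ-converges to $\mathcal E_\varphi$, which gives (a).

For (b), let $|k|\le1$ and $\mathbb E_\mu[k\mid\nabla\varphi]=0$. Then $P_t\varphi=\varphi$, so $\mathcal D(\varphi)=0$. Testing with all multiples of $g$ shows that $\int kg\,d\mu=0$. Since $k$ is arbitrary, $g=\mathbb E_\mu[g\mid\nabla\varphi]$.

**Step 5: general $\rho$.** Statement (b) does not involve $\rho$. For (a), indicate the weight by a superscript, fix a constant $M>\max\rho$, and take the sequence $g_n$ obtained for constant weight. By (3.1) and lower semicontinuity of $\mathcal E^{M-\rho}$,
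$$
\limsup_n\mathcal E^\rho_{\varphi_n}(g_n)=\mathcal E^M_\varphi(g)-\liminf_n\mathcal E^{M-\rho}_{\varphi_n}(g_n)\le\mathcal E^\rho_\varphi(g).\qquad∎
$$

## 4. The influence function of a general target

### 4.1 Convergence in $L^2$

**Proposition 4.1.** *The map $\nu\mapsto g_\nu$ extends from finitely supported measures to a continuous map $\mathcal P\to L^2(\mu)$. For every $\nu$ we have $g_\nu=u_\nu\circ T_\nu$, where $|u_\nu|\le C$ and $\int u_\nu\,d\nu=0$. Formulas (1.1) and (1.2) hold.*

*Proof.* Let $\nu_n\to\nu$ be finitely supported. A subscript $n$ refers to the diagram of $\nu_n$. Write $\varphi=\varphi_\nu$ and $T=T_\nu$.

Let $\mathcal E_\varphi(v)<\infty$, and choose $v_n\to v$ as in Theorem 3.1(a). We first show that $\int\omega_n\,\partial v_n\,d\sigma_n$ has a limit depending only on $\varphi$ and $v$. For $V\in C_c^1(\Omega;\mathbb R^d)$, expanding the square gives
$$
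\int\Big(\partial v_n-\frac{V\cdot\partial y}\rho\Big)^2d\sigma_n=\mathcal E_{\varphi_n}(v_n)+2\int v_n\operatorname{div}V\,dx+Q_{\varphi_n}(V).
$$
This converges to
$$\delta(V):=\mathcal E_\varphi(v)+2\int v\operatorname{div}V\,dx+Q_\varphi(V),$$
and $\inf_V\delta(V)=0$ by the definition of $\mathcal E_\varphi$. The divergence theorem on each cell gives
$$
\int\omega_n\frac{V\cdot\partial y}\rho\,d\sigma_n=-\int\big[F(x,T_n)\operatorname{div}V+\nabla_xF(x,T_n)\cdot V\big]dx .
$$
This converges to the same expression with $T$ in place of $T_n$, which we call $J(V)$. Since $\|\omega_n\|_{L^2(\sigma_n)}\le C$,
$$
\limsup_n\Big|\int\omega_n\,\partial v_n\,d\sigma_n-J(V)\Big|\le C\delta(V)^{1/2}.
$$
So the limit exists and equals $\Lambda(v):=\lim_{\delta(V)\to0}J(V)$.

By (2.6) and Lemma 2.2(i), the sequence $g_{\nu_n}$ is precompact in $L^2$. Let $g$ be its limit along a subsequence. Then $g$ has mean zero and finite energy. For every real $t$,
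$$\liminf_n\mathcal E_{\varphi_n}(v_n+tg_{\nu_n})\ge\mathcal E_\varphi(v+tg).$$
Expand both sides. The terms of order zero cancel, and the terms of order $t^2$ have bounded coefficients. Letting $t\to0$ from both sides gives $\mathcal E_{\varphi_n}(g_{\nu_n},v_n)\to\mathcal E_\varphi(g,v)$. By (2.3),
$$
\mathcal E_\varphi(g,v)=\int hv\,d\mu+\Lambda(v)\qquad\text{for every }v\text{ of finite energy}. \tag{4.1}
$$
This equation has at most one mean-zero solution. So $g_{\nu_n}$ converges to a limit $g_\nu$ that does not depend on the approximating sequence. Continuity on $\mathcal P$ follows by a diagonal argument. Theorem 3.1(b) gives $g_\nu=u_\nu\circ T_\nu$.

In the smooth case, $J(V)=\int\nabla_yF(x,T)\cdot D^2\varphi\,V\,dx$, and $\delta(V)\to0$ means that $D^2\varphi\,V\to\rho\nabla v$ in $L^2$. So (4.1) is (1.2).

Finally, let $k$ be as in (1.1) and put $\nu^r=(1+rk)\nu$. For finitely supported $\nu$ and small $t$, (2.4) reads
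$$
\theta(\nu^t)-\theta(\nu)=\int_0^t\!\!\int g_{\nu^r}\,\frac{k}{1+rk}\circ T_{\nu^r}\;d\mu\,dr .
$$
This extends to all $\nu$ by approximation, recentering $k$ along the way. The inner integral is continuous in $r$, and (1.1) follows. ∎

When $F=0$, the limiting variance vanishes only in the trivial case $\mathbb E_\mu[h\mid T_\nu]=0$. Indeed, $f\circ T_\nu$ has finite energy for every $f\in C^1$, by Lemma 2.1 and lower semicontinuity, so it can be used in (4.1).

### 4.2 Convergence at individual atoms

To resample one observation, we must evaluate the influence function at an atom of mass at most $1/n$. Convergence in $L^2$ does not control this value. The next lemma rules out spikes.

For $\varphi\in\mathcal K$, let $\ell_{x'}$ be its tangent plane at a point $x'$ of differentiability. For bounded $g$, define
$$
g^t(x)=\operatorname*{ess\,sup}_{x'\in\Omega}\Phi(x,x'),\qquad\Phi(x,x')=g(x')-\frac{\varphi(x)-\ell_{x'}(x)}t .
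$$
This extends (2.7). The function $g^t$ is $(2R/t)$-Lipschitz, and it decreases as $t\downarrow0$.

**Lemma 4.2.** *Let $\varphi_n\to\varphi$ be polyhedral. Let $v_n$ be constant on the cells of $\varphi_n$, with $|v_n|\le M$ and $(Lv_n)_i\le Mm_i$ for all $i$. Suppose that $v_n\to g$ in $L^2$. Then:*

(i) *$v_n^t(x)\to g^t(x)$ for all $x\in\Omega$ and $0<t\le1$;*

(ii) *$g^t\downarrow g$ a.e. as $t\downarrow0$.*

*Proof.* Write $\varphi_n=\varphi_z$, suppressing $n$ in $z$. By Lemma 2.4,
$$
m_i(z+tv_n)\le C_\rho e^Mm_i(z)\qquad(0<t\le1). \tag{4.2}
$$

(i) Define $\Phi_n$ from $(\varphi_n,v_n)$ as $\Phi$ was defined from $(\varphi,g)$. Then $\varepsilon_n(x')=\sup_x|\Phi_n(x,x')-\Phi(x,x')|$ tends to zero in measure. Hence $\liminf_nv_n^t(x)\ge g^t(x)$.

For the upper bound, note that for a.e. $x'$ we have $\Phi(x,x')\le g^t(x)$ for all $x$. This follows by taking a countable dense set of points $x$. Fix $\eta>0$, and call a cell *bad* if $\varepsilon_n>\eta$ a.e. on it. The bad cells have total mass $o(1)$.

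If $C_i(z)$ is not bad, choose a typical $x'\in C_i(z)$ with $\varepsilon_n(x')\le\eta$. For $x\in C_i(z+tv_n)$, the maximum in (2.7) is attained at $i$. Hence
$$v_n^t(x)=\Phi_n(x,x')\le g^t(x)+\eta.$$
By (4.2), this inequality holds outside a set of measure $o(1)$. Both sides are uniformly Lipschitz, so $\limsup_nv_n^t\le g^t+\eta$ everywhere.

(ii) By (i), $g^t\ge g$ a.e. If the claim fails, there is $\eta>0$ with $\int(g^t-g)\,d\mu\ge2\eta$ for all $t$. By (i) we can choose $t_n\to0$ so slowly that $\int(v_n^{t_n}-v_n)\,d\mu\ge\eta$ for large $n$.

Let $k_n$ equal $m_i(z+t_nv_n)/m_i(z)$ on $C_i(z)$. By (4.2), a subsequence of $k_n$ converges weak-$*$ in $L^\infty$ to some $k$. By (2.8),
$$
\int g\,(k-1)\,d\mu=\lim_n\int v_n(k_n-1)\,d\mu\ge\eta . \tag{4.3}
$$
On the other hand, $(\nabla\varphi_n)_\#(k_n\mu)=(\nabla\varphi_{z+t_nv_n})_\#\mu$, and $\varphi_{z+t_nv_n}\to\varphi$. In the limit, $(\nabla\varphi)_\#(k\mu)=(\nabla\varphi)_\#\mu$. So $k-1$ is orthogonal to every bounded function of $\nabla\varphi$.

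Finally, $\mathcal E_{\varphi_n}(v_n)=\langle v_n+M,Lv_n\rangle\le2M^2$, so $g$ has finite energy. By Theorem 3.1(b) it is a function of $\nabla\varphi$. This contradicts (4.3). ∎

**Proposition 4.3.** *For every $\nu\in\mathcal P$ there is a null set $\mathcal N_\nu\subset\Omega$ with the following property. Let $x\notin\mathcal N_\nu$. Let $\nu_n\to\nu$ be any finitely supported measures, and let $y^{(n)}$ be atoms of $\nu_n$ with $y^{(n)}\to T_\nu(x)$. Then*
$$u_{\nu_n}(y^{(n)})\to g_\nu(x).$$

*Proof.* Write $\varphi=\varphi_\nu$ and $T=T_\nu$. The barriers $w_n$ of Lemma 2.1 converge boundedly a.e. to
$$w(x)=|T(x)|^2+A\big(\varphi(x)-x\cdot T(x)\big).$$
By (2.5) and Proposition 4.1, Lemma 4.2 applies to $v_n=\pm g_{\nu_n}+Kw_n$, with limits $g_\pm=\pm g_\nu+Kw$.

These limits depend only on $\nu$. So does the null set $\mathcal N_\nu$ of points where $\varphi$ is not differentiable or where $g_\pm^t\downarrow g_\pm$ fails.

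Let $x\notin\mathcal N_\nu$. The affine piece of $\varphi_{\nu_n}$ with slope $y^{(n)}$ has intercept
$$
z^{(n)}=\min_{x'\in\overline\Omega}\big(\varphi_{\nu_n}(x')-x'\cdot y^{(n)}\big)\ \longrightarrow\ \varphi(x)-x\cdot T(x).
$$
Thus the value of $w_n$ at this atom tends to $w(x)$, and $\varphi_{\nu_n}(x)-x\cdot y^{(n)}-z^{(n)}\to0$. Use this atom in the maximum (2.7) and apply Lemma 4.2(i):
$$
\limsup_n\big(\pm u_{\nu_n}(y^{(n)})\big)+Kw(x)\le\lim_nv_n^t(x)=g_\pm^t(x).
$$
Let $t\downarrow0$. The two signs together give the claim. ∎

## 5. Proof of Theorem A

Since $\mathcal P$ is compact, it suffices to prove the variance estimate when the $n$-th sample is drawn from $\nu_n$, where $\nu_n\to\nu$ is an arbitrary convergent sequence.

Let $Z_1',Z_1,Z_2,\dots$ be independent with law $\mu$. Realize the $n$-th sample as $Y_i=T_{\nu_n}(Z_i)$, and put $Y_1'=T_{\nu_n}(Z_1')$. Almost surely $Y_1\to T_\nu(Z_1)$ and $Y_1'\to T_\nu(Z_1')$. Also $\hat\nu_n\to\nu$ almost surely. To see this, apply the law of large numbers to $\sup_{j\ge j_0}|T_{\nu_j}-T_\nu|$ and let $j_0\to\infty$.

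Put $W_n=\theta(\hat\nu_n)-\frac1n\sum_ig_\nu(Z_i)$. By (2.4), replacing $Z_1$ with $Z_1'$ changes $W_n$ by $\eta_n/n$, where
$$
\eta_n=\int_0^1\big[u_{\nu_{n,t}}(Y_1')-u_{\nu_{n,t}}(Y_1)\big]dt-g_\nu(Z_1')+g_\nu(Z_1),\qquad\nu_{n,t}=\hat\nu_n+\frac tn\big(\delta_{Y_1'}-\delta_{Y_1}\big).
$$
For $0<t<1$, both $Y_1$ and $Y_1'$ are atoms of $\nu_{n,t}$, and $\nu_{n,t}\to\nu$. Almost surely $Z_1,Z_1'\notin\mathcal N_\nu$. By (2.6) and Proposition 4.3, $\eta_n$ is bounded and tends to zero almost surely. The Efron–Stein inequality gives
$$n\operatorname{Var}W_n\le\tfrac12\,\mathbb E\eta_n^2\to0.$$
Finally, $u_{\nu_n}(Y_i)=g_{\nu_n}(Z_i)$ and $\|g_{\nu_n}-g_\nu\|_2\to0$. This proves Theorem A. ∎

We also need a version with random weights. Let $G_1,G_2,\dots$ be independent standard exponential variables, independent of the $Z$'s. Put
$$\overline G_n=\sum_{i\le n}G_i,\qquad M_i=G_i/\overline G_n,\qquad\tilde\nu_n=\sum_{i\le n}M_i\delta_{Y_i}.$$
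The vector $(M_i)$ is uniform on the simplex.

**Lemma 5.1.** *In the setting above, $\tilde\nu_n\to\nu$ almost surely, and*
$$
n\operatorname{Var}\Big(\theta(\tilde\nu_n)-\int u_{\nu_n}d\tilde\nu_n\Big)\to0,\qquad\mathbb E\int(u_{\tilde\nu_n}-u_{\nu_n})^2d\tilde\nu_n\to0 .
$$

*Proof.* The almost sure convergence follows as before. Put $\widetilde W_n=\theta(\tilde\nu_n)-\sum_iM_ig_\nu(Z_i)$. As above, resampling $Z_1$ changes $\widetilde W_n$ by $M_1\tilde\eta_n$, where $\tilde\eta_n$ is bounded and tends to zero almost surely. Moreover,
$$
\frac{\partial\widetilde W_n}{\partial G_1}=\frac{\eta_n'}{\overline G_n},\qquad\eta_n'=u_{\tilde\nu_n}(Y_1)-g_\nu(Z_1)+\sum_iM_ig_\nu(Z_i).
$$
By Proposition 4.3, $\eta_n'$ is also bounded and tends to zero almost surely.

Use the tensorization of variance and the exponential Poincaré inequality $\operatorname{Var}f(G_1)\le4\,\mathbb Ef'(G_1)^2$ [BL]. They give
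$$
n\operatorname{Var}\widetilde W_n\le\tfrac12\,\mathbb E(nM_1\tilde\eta_n)^2+4\,\mathbb E\big(n\eta_n'/\overline G_n\big)^2 .
$$
This tends to zero, because $nM_1$ and $n/\overline G_n$ are bounded in $L^4$ for $n\ge5$. We may replace $g_\nu$ by $g_{\nu_n}$, since
$$n\operatorname{Var}\sum_iM_i(g_\nu-g_{\nu_n})(Z_i)\le2\|g_\nu-g_{\nu_n}\|_2^2.$$
The last expectation in the statement equals $\mathbb E\big[nM_1(u_{\tilde\nu_n}(Y_1)-g_{\nu_n}(Z_1))^2\big]$. It tends to zero by Propositions 4.1 and 4.3. ∎

## 6. The optimal matching

### 6.1 The diagram determined by $n-1$ source points

Let $\mathcal G$ be an $N$-dimensional space of functions in some $L^2(\sigma)$, with orthonormal basis $\phi_1,\dots,\phi_N$. The *determinantal law* of $\mathcal G$ is
$$\frac1{N!}\det[\phi_l(x_k)]^2\,\sigma^{\otimes N}(dx).$$
It does not depend on the basis. It is a probability measure by Andréief's identity,
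$$
\int\det[f_l(x_k)]\det[f'_l(x_k)]\,d\sigma^{\otimes N}=N!\,\det\Big[\int f_lf'_{l'}\,d\sigma\Big]_{l,l'}. \tag{6.1}
$$

Fix distinct $y_1,\dots,y_n\in B$. Say that $z\in U$, with $z_n=0$, *fits* $(x_1,\dots,x_{n-1})$ if each $x_k$ lies in exactly two cells of $z$, and the resulting $n-1$ pairs of indices form a spanning tree on $\{1,\dots,n\}$. This is the tree of the tropical Cramer rule [RST].

Suppose that $z$ fits. Root the tree at $r$, and assign each $x_k$ to the endpoint $\pi_r(k)$ of its edge that is farther from $r$. Then $\pi_r$ is a bijection onto $\{1,\dots,n\}\setminus\{r\}$, and each point lies in the cell assigned to it. Since $x\cdot y_i\le\varphi_z(x)-z_i$, with equality on $C_i$, this bijection maximizes $\sum_kx_k\cdot y_{\pi_r(k)}$. The maximum is
$$
\sum_{k<n}\varphi_z(x_k)-\sum_{i\ne r}z_i. \tag{6.2}
$$
In the same way, if $x_n\in C_r$, then $\pi_r$ together with $n\mapsto r$ is an optimal matching of all $n$ points.

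**Lemma 6.1.** *Almost surely, exactly one $z$ fits $(X_1,\dots,X_{n-1})$. The vector $m(z)$ is uniform on the simplex. Given $z$, the points $(X_1,\dots,X_{n-1})$ have the determinantal law of*
$$\mathcal G_z=\{\partial v:v\in\mathbb R^n\}\subset L^2(\sigma_z).$$

The law of $m(z)$ is due to Xu [X, proof of Theorem 2], by a different argument. We need the conditional law as well.

*Proof.* By (6.2), $z_r-z_n$ is the difference of two optimal assignment values. So at most one $z$ fits.

Fix an ordered list of edges $(i_k,j_k)_{k<n}$ that forms a spanning tree. Slice the $k$-th copy of $\Omega$ by the hyperplanes $x_k\cdot(y_{j_k}-y_{i_k})=t_k$, so that
$$dx_k=dt_k\,\frac{d\mathcal H^{d-1}}{|y_{j_k}-y_{i_k}|}.$$
If $z$ fits with these edges, then $t_k=z_{i_k}-z_{j_k}$. The linear map $(z_1,\dots,z_{n-1})\mapsto t$ is the reduced incidence matrix of a tree, so its determinant is $\pm1$.

Let $\mathbf e_1,\dots,\mathbf e_{n-1}$ be the first coordinate vectors of $\mathbb R^n$. For points $x_k$ on facets, $\det[\partial\mathbf e_l(x_k)]^2$ equals $1$ if their edges form a spanning tree, and $0$ otherwise. Summing over the lists of edges gives, for measurable $\Psi\ge0$,
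$$
\mathbb E\sum_{z\text{ fits }X}\Psi(z,X)=\int_{U\cap\{z_n=0\}}\int\Psi(z,x)\det[\partial\mathbf e_l(x_k)]^2\,\sigma_z^{\otimes(n-1)}(dx)\,dz .
$$
By (6.1), the inner measure has total mass $(n-1)!\det(L_{ij})_{i,j<n}$. This determinant is the Jacobian of the diffeomorphism $z\mapsto(m_1,\dots,m_{n-1})$, whose image has volume $1/(n-1)!$.

Taking $\Psi=1$ shows that the expected number of fitting $z$ is one. So exactly one fits, almost surely. The displayed formula is then the joint law of $(z,X)$, and the other assertions follow. ∎

### 6.2 Interpolation at determinantal points

Part (a) of the next lemma is due to Ermakov and Zolotukhin [EZ]. Part (b) uses a determinant computation familiar from volume sampling [DW].

**Lemma 6.2.** *Let $(X_1,\dots,X_N)$ have the determinantal law of $\mathcal G$, and let $\chi\in L^2(\sigma)$ be orthogonal to $\mathcal G$. Let $I=\sum_l\alpha_l\phi_l$ be the element of $\mathcal G$ that agrees with $\chi$ at $X_1,\dots,X_N$. Then, with norms in $L^2(\sigma)$:*

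(a) *$\mathbb E\alpha_l=0$ and $\mathbb E\alpha_l^2\le\|\chi\|^2$ for each $l$.*

(b) *For $0\le j\le N$,*
$$\mathbb E\big\|\mathbb E[I\mid X_1,\dots,X_j]\big\|^2\le\frac j{N+1-j}\,\|\chi\|^2.$$

*Proof.* (a) By Cramer's rule, $\alpha_l=\Delta_l/\Delta$. Here $\Delta$ is the determinant in the density, and $\Delta_l$ is obtained from it by replacing $\phi_l$ with $\chi$. By (6.1), $\int\Delta_l\Delta=0$ and $\int\Delta_l^2=N!\,\|\chi\|^2$.

(b) Assume $\|\chi\|=1$. Condition on $X_1,\dots,X_j$, and let $\mathcal G_j\subset\mathcal G$ be the subspace of functions vanishing at these points. In an orthonormal basis adapted to $\mathcal G_j$, the determinant $\Delta$ is block triangular. This has two consequences.

- The remaining points have the determinantal law of $\mathcal G_j$.
- The density of $(X_1,\dots,X_j)$ is $\frac{(N-j)!}{N!}\det\mathbf K$, where $\mathbf K=\big[\sum_l\phi_l(x_a)\phi_l(x_b)\big]_{a,b\le j}$.

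Let $I_j\in\mathcal G$ be the interpolant of $\chi$ at $X_1,\dots,X_j$ of least norm. Then $\chi-I_j$ is orthogonal to $\mathcal G_j$, and $I-I_j\in\mathcal G_j$ interpolates it at the remaining points. By (a), $\mathbb E[I\mid X_1,\dots,X_j]=I_j$.

With $\mathbf c=(\chi(X_a))_{a\le j}$,
$$1+\|I_j\|^2=1+\mathbf c^T\mathbf K^{-1}\mathbf c=\frac{\det(\mathbf K+\mathbf c\mathbf c^T)}{\det\mathbf K}.$$
The matrix $\mathbf K+\mathbf c\mathbf c^T$ is the analogue of $\mathbf K$ for the $(N+1)$-dimensional space $\mathcal G\oplus\mathbb R\chi$. So its determinant integrates to $(N+1)!/(N+1-j)!$. Hence $\mathbb E(1+\|I_j\|^2)\le(N+1)/(N+1-j)$. ∎

### 6.3 Proof of Theorem B

For fixed $n$, the variance in Theorem B is continuous in $\nu$. This follows from the coupling $Y_i=T_\nu(Z_i)$, the almost sure uniqueness of the matched points, and Proposition 4.1. Atomless measures are dense in $\mathcal P$. So it suffices to consider atomless sampling laws $\nu_n\to\nu$. The points of $Y=(Y_1,\dots,Y_n)$ are then distinct.

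Put
$$
\widetilde F(x,y)=F(x,y)-a_{\nu_n}(x)-u_{\nu_n}(y),\qquad S=\sum_{k=1}^n\widetilde F(X_k,Y_{\pi(k)}).
$$
We must show that $\operatorname{Var}S=o(n)$. Let $S_j=\mathbb E[S\mid Y,X_1,\dots,X_j]$. Fix $\varepsilon\in(0,1)$ and put $n_0=\lfloor(1-\varepsilon)n\rfloor$. Then
$$
\operatorname{Var}S=\operatorname{Var}S_{n_0}+\sum_{j=n_0}^{n-1}\mathbb E(S_{j+1}-S_j)^2. \tag{6.3}
$$

**Step 1: $\operatorname{Var}S_{n_0}=o(n)$.** Let $z^{(k)}$ fit $(X_l)_{l\ne k}$, and put $T^{(k)}=\nabla\varphi_{z^{(k)}}$. By Section 6.1,
$$Y_{\pi(k)}=T^{(k)}(X_k)\quad\text{almost surely}.$$
The map $T^{(k)}$ does not depend on $X_k$. By Lemma 6.1, $(Y,T^{(k)})$ has the same law as $(Y,T_{\tilde\nu_n})$. Write $S=\sum_k\beta_k+\sum_k\zeta_k$, where
$$
\beta_k=\int\widetilde F(x,T^{(k)}(x))\,d\mu(x),\qquad\zeta_k=\widetilde F(X_k,T^{(k)}(X_k))-\beta_k .
$$
Up to an additive constant, $\beta_k$ has the law of $\theta(\tilde\nu_n)-\int u_{\nu_n}d\tilde\nu_n$. By Lemma 5.1,
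$$\operatorname{Var}\sum_k\beta_k\le n^2\operatorname{Var}\beta_1=o(n).$$
Next,
$$
\widetilde F(x,T_{\tilde\nu_n})=\big[F(x,T_{\tilde\nu_n})-F(x,T_{\nu_n})\big]+\big[g_{\nu_n}-g_{\tilde\nu_n}\big]+(u_{\tilde\nu_n}-u_{\nu_n})\circ T_{\tilde\nu_n}.
$$
Each term tends to zero in $L^2(\mathbb P\otimes\mu)$, by Proposition 4.1 and Lemma 5.1. Hence $\mathbb E\zeta_1^2\to0$.

Let $\Xi=\sum_k\zeta_k$. Conditionally on $Y$, take Hoeffding decompositions in $X_1,\dots,X_n$, with components indexed by sets $D\subset\{1,\dots,n\}$. Since $\zeta_k$ has mean zero in the variable $X_k$, its components $\zeta_{k,D}$ vanish unless $k\in D$. Therefore
$$\mathbb E\,\Xi_D^2\le|D|\sum_{k\in D}\mathbb E\zeta_{k,D}^2.$$
By symmetry, $\mathbb E\,\Xi_D^2$ depends only on $|D|$. Among the sets of size $r$, the proportion contained in $\{1,\dots,n_0\}$ is at most $(1-\varepsilon)^r$. Thus
$$
\mathbb E\big(\mathbb E[\Xi\mid Y,X_1,\dots,X_{n_0}]\big)^2\le\sum_D(1-\varepsilon)^{|D|}\,\mathbb E\,\Xi_D^2\le\sup_r\big(r(1-\varepsilon)^r\big)\;n\,\mathbb E\zeta_1^2=o(n).
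$$
This completes Step 1.

**Step 2: for $0\le j\le n-1$,**
$$
\mathbb E(S_{j+1}-S_j)^2\le C\Big(\frac n{n-j}\Big)^{1-1/d}. \tag{6.4}
$$
Let $\mathbb E_n$ denote integration over $X_n$ alone. By symmetry, $S_{j+1}-S_j$ has the law of
$$\mathbb E[S-\mathbb E_nS\mid Y,X_1,\dots,X_j,X_n].$$
Work in the diagram $z=z^{(n)}$. Define $f\in\mathbb R^n$ by
$$
f_r=\text{const}-\sum_{k<n}F(X_k,Y_{\pi_r(k)}),
$$
with the constant chosen so that $f$, as a function on the cells, has $\mu$-mean zero. Moving the root across the edge of $X_k$ changes the partner of $X_k$ and of no other point. Hence
$$\partial f(X_k)=\omega(X_k)\qquad(k<n).$$
If $X_n\in C_r$, the optimal matching is $\pi_r$ together with $n\mapsto r$. Since $F$ and $a_{\nu_n}$ are uniformly bounded,
$$S-\mathbb E_nS=-f(X_n)+O(1).$$
Condition additionally on $z$ and apply Jensen's inequality. Since $X_n$ is independent of the other variables,
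$$
\mathbb E(S_{j+1}-S_j)^2\le C+2\,\mathbb E\|f^{(j)}\|_2^2,\qquad f^{(j)}:=\mathbb E[f\mid Y,z,X_1,\dots,X_j]. \tag{6.5}
$$

Now fix $Y$ and $z$; the remaining expectations in this step are conditional on them. Let $u$ be the discrete influence function of this diagram. By (2.3) with $h=0$, $\partial u$ is the orthogonal projection of $\omega$ onto $\mathcal G_z$. So $\chi=\omega-\partial u$ is orthogonal to $\mathcal G_z$ and has norm at most $C$. Its interpolant at $X_1,\dots,X_{n-1}$ is $\partial(f-u)$.

Let $e_1,\dots,e_{n-1}$ be mean-zero eigenvectors from Lemma 2.2(ii), chosen so that the $\partial e_l$ form an orthonormal basis of $\mathcal G_z$. They are orthogonal in $L^2(\mu)$, and $\|e_l\|_2^2=1/\lambda_l\le Cl^{-1/d}$. Write $f^{(j)}-u=\sum_l\bar\alpha_le_l$. Lemmas 6.1 and 6.2 give
$$
\mathbb E\bar\alpha_l^2\le C\quad\text{for each }l,\qquad\sum_l\mathbb E\bar\alpha_l^2\le Cl_0,\qquad l_0:=\Big\lceil\frac n{n-j}\Big\rceil.
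$$
Use the first bound for $l\le l_0$ and the second for $l>l_0$:
$$
\mathbb E\|f^{(j)}-u\|_2^2=\sum_l\frac{\mathbb E\bar\alpha_l^2}{\lambda_l}\le C\sum_{l\le l_0}l^{-1/d}+Cl_0^{-1/d}\,l_0\le Cl_0^{1-1/d}.
$$
Since $|u|\le C$, (6.5) gives (6.4).

**Conclusion.** Summing (6.4) over $j\ge n_0$ gives at most $Cn^{1-1/d}(n-n_0)^{1/d}$. By (6.3) and Step 1,
$$\limsup_n\frac{\operatorname{Var}S}n\le C\varepsilon^{1/d}.$$
Let $\varepsilon\to0$. ∎

## 7. Consequences

**Corollary 7.1.** *Let $d\ge2$ and $\nu\in\mathcal P$.*

(i) *(Potentials.) The field $\sqrt n(\varphi_{\hat\nu_n}-\mathbb E\varphi_{\hat\nu_n})1_\Omega$ converges in law to a centered Gaussian element of $H^{-s}(\mathbb R^d)$, for every $s>d/2$.*

(ii) *(Plans.) Let $\gamma_n$ be either $(\mathrm{id},T_{\hat\nu_n})_\#\mu$ or $\frac1n\sum_k\delta_{(X_k,Y_{\pi(k)})}$. Then $\sqrt n(\gamma_n-\mathbb E\gamma_n)$ converges in law to a centered Gaussian element of $H^{-s}(\mathbb R^{2d})$, for every $s>d+2$.*

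(iii) *(Bootstrap.) Almost surely $\int u_{\hat\nu_n}^2d\hat\nu_n\to\operatorname{Var}_\nu u_\nu$. If $\hat\nu_n^*$ is the bootstrap empirical measure, the conditional law of $\sqrt n\big(\theta(\hat\nu_n^*)-\mathbb E^*\theta(\hat\nu_n^*)\big)$ converges almost surely to $N(0,\operatorname{Var}_\nu u_\nu)$.*

*Proof.* The statistics are linear in $(h,F)$. So Theorems A and B give convergence of finite-dimensional distributions in (i) and (ii).

For (i), Theorem C bounds the variance of the Fourier transform of the field, uniformly in the frequency and in $n$. So the field is bounded in $L^2(\mathbb P;H^{-s'})$ for $d/2<s'<s$. Its support lies in a fixed compact set, so it is tight in $H^{-s}$.

For (ii), the two theorems and the uniform boundedness principle give $n\operatorname{Var}\int F\,d\gamma_n\le C\|F\|_{C^2}^2$. Apply this to trigonometric functions and argue as in (i).

For (iii), $\|g_{\hat\nu_n}\|_2\to\|g_\nu\|_2$ almost surely by continuity. Apply the uniform estimate of Theorem A with sampling law $\hat\nu_n$, and then Lindeberg's theorem. ∎

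**Corollary 7.2 (centering at the population value).** *Suppose that $\varphi_\nu$ extends to a $C^2$ function on $\mathbb R^d$ whose Hessian lies between two positive multiples of the identity. Suppose also that $u_\nu$ has a version in $C^2(B)$. Then the biases of $\theta(\hat\nu_n)$ and, when $h=0$, of $\Theta_n$ are $O\big(\mathbb EW_2^2(\hat\nu_n,\nu)\big)$. For $d\le3$, both CLTs therefore hold with centering $\theta(\nu)$.*

*Proof.* We use the Taylor argument of [GMS, K]. Put $W=\nabla_yF(x,T_\nu)-\nabla u_\nu(T_\nu)$. Then
$$F(x,y)-a_\nu(x)-u_\nu(y)=W(x)\cdot(y-T_\nu(x))+O\big(|y-T_\nu(x)|^2\big).$$
Equation (1.2) says that $\int(hv+W\cdot\nabla v)\,d\mu=0$ for all $v\in H^1$. Taking $v=\varphi_{\nu'}-\varphi_\nu$ gives
$$
\Big|\theta(\nu')-\theta(\nu)-\int u_\nu\,d\nu'\Big|\le C\|T_{\nu'}-T_\nu\|_2^2\le CW_2^2(\nu',\nu).
$$
The last inequality is [MBNW1, Theorem 6]. Taking $\nu'=\hat\nu_n$ settles the one-sample case.

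By Section 6, $\mathbb E\Theta_n=\mathbb E\theta(\tilde\nu_n)$. By Xu's identity [X, Theorem 2], $\mathbb EW_2^2(\tilde\nu_n,\nu)$ equals the expected squared distance between two independent copies of $\hat\nu_n$. This is at most $4\,\mathbb EW_2^2(\hat\nu_n,\nu)$.

Finally, $\nu$ is a Lipschitz image of $\mu$, so the standard matching estimate gives $\mathbb EW_2^2(\hat\nu_n,\nu)=O(n^{-2/d}\log n)$; see [GMS, Section 2.3]. For $d\le3$ this is $o(n^{-1/2})$. ∎
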